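\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{disclaimer}[theorem]{Disclaimer}
\numberwithin{equation}{section}

\newcommand{\Db}{D^b_{\operatorname{coh}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
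\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\fil}{\mathrm{fil}}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbb{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HN}{HN}

\title[Thresholds and Rouquier dimension]{Log canonical thresholds compute the Rouquier dimension of local complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Rouquier dimension of the bounded derived category of every quasi-projective local complete intersection $X$ in characteristic zero. If $X$ has codimension $c$ in a smooth variety $Y$, then it equals $\dim X+\lfloor 2(c-\lct(Y,X))\rfloor$. The singularities need not be isolated and $X$ need not be reduced. We draw three conclusions. Firstly, Orlov's conjecture holds in characteristic zero, and we find exactly which local complete intersections satisfy the same equality. Secondly, the Rouquier dimension of such schemes is invariant under \'etale covers, with no affineness assumption. Thirdly, the threshold can be read off from the Rouquier dimensions of the powers of $X$.
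\end{abstract}

\maketitle

\section{Introduction}

This paper gives an exact formula for the Rouquier dimension of a local complete intersection in terms of a birational invariant of its singularities, see Theorem~\ref{thm:main}.

For an object $G$ of a triangulated category $\mathcal{T}$, let $\langle G\rangle_n$ consist of the objects obtained from $G$ by finite sums, shifts, retracts, and at most $n-1$ cones \cite{BVdB}. The \textit{Rouquier dimension} $\dim\mathcal{T}$ is the least $n$ for which some $G$ satisfies $\langle G\rangle_{n+1}=\mathcal{T}$ \cite{Rouquier}. Our concern is $\Db(X)$, the bounded derived category of coherent sheaves on a scheme $X$.

When $X$ is a smooth quasi-projective variety, this number lies between $\dim X$ and $2\dim X$ \cite{Rouquier}, and Orlov conjectured that it equals $\dim X$ \cite[Conjecture 10]{Orlov}. The known cases include curves \cite{Orlov}, quasi-affine varieties \cite{Olander}, toric varieties \cite{FH,HHL}, and, very recently, rational surfaces and projective bundles over curves \cite{KP}. The last paper surveys the evidence and records the conjecture as open.

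For singular $X$ the Krull dimension is no longer the right answer, and the literature consists mostly of estimates. There are lower bounds by the Krull dimension \cite{Rouquier,Mifune} and, for a complete intersection ring, by the codimension minus one \cite{BIKO}. Upper bounds involve Loewy lengths, Jacobian ideals, or a resolution of singularities \cite{Rouquier,DT,LO}. Lank and Olander \cite{LO} showed that it is enough to build the perfect complexes. They also proved invariance under \'etale covers of affine schemes with a dualizing complex, and found the value $1$ for affine nodal curves.

Let $X$ be a local complete intersection of pure dimension $d$ over a field of characteristic zero, embedded with codimension $c\geq 1$ in a smooth scheme $Y$. We define its \textit{defect} by
\begin{displaymath}
\df(X):=c-\lct(Y,X)=\sup_{m\geq 0}\frac{\dim J_m(X)}{m+1}-d.
\end{displaymath}
Here $\lct$ is the log canonical threshold and $J_m(X)$ is the scheme of $m$-jets. The second equality is Musta\c{t}\u{a}'s theorem \cite{Mustata}. It shows that this non-negative rational number depends only on $X$.

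\begin{theorem}\label{thm:main}
Let $X$ be a quasi-projective local complete intersection of pure dimension $d$ over a field of characteristic zero. Then
\begin{displaymath}
\dim \Db(X)=d+\lfloor 2\df(X)\rfloor .
\end{displaymath}
\end{theorem}

Smooth schemes have defect zero, so Theorem~\ref{thm:main} contains Orlov's conjecture in characteristic zero. It also locates the point at which his equality breaks down: one has $\dim\Db(X)=\dim X$ if, and only if, $\lct(Y,X)>c-\frac12$. The upper bound rests on the following statement, which saves one cone for complexes restricted to a fixed divisor.

\begin{theorem}\label{thm:divisor}
Let $Z$ be a separated scheme of finite type over a field of characteristic zero. Suppose $Z$ has pure dimension $N$ and rational singularities.
\begin{enumerate}
\item For each effective Cartier divisor $H\subseteq Z$, there is $G\in\Db(Z)$ such that $P\otimes\OO_H\in\langle G\rangle_N$ for all perfect complexes $P$ on $Z$.
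\item $\dim\Db(Z)=N$.
\end{enumerate}
\end{theorem}

Our proof of Theorem~\ref{thm:divisor} goes through algebraic $K$-theory. Serre duality detects a nonzero composite of ghost maps by pairing it with a Hochschild homology class. On a divisor, this class comes from the $K$-theory of nilpotent endomorphisms. The ghost condition lets us move the pairing to an abelian category, where d\'evissage kills it.

To obtain the upper bound in Theorem~\ref{thm:main}, we add the squares of $e$ new variables to the equations of $X$. The resulting scheme has rational singularities once $e>2\df(X)$. For the lower bound we take $e\leq 2\df(X)$, and realize the socle of local cohomology as the trace of a composite of $d+e$ ghost maps between matrix factorizations.

The formula settles the behavior of Rouquier dimension under covers and products. For local complete intersections, the case $m=0$ of part (1) below removes the affineness assumption from \cite[Theorem 1.3]{LO}.

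\begin{corollary}\label{cor:main}
Let $X$ and $X'$ be schemes over $k$ as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item If $X'\to X$ is smooth and surjective of relative dimension $m$, then $\dim\Db(X')=\dim\Db(X)+m$.
\item $\dim\Db(X)$ is the maximum of $\dim\Db(\OO_{X,x})$ over the closed points $x$ of $X$.
\item One has
\begin{displaymath}
\lim_{m\to\infty}\frac{\dim\Db(X^m)}{m}=\dim X+2\df(X).
\end{displaymath}
This number depends only on the $k$-linear dg category $\Db(X)$.
\end{enumerate}
\end{corollary}

For instance, a cuspidal cubic has Rouquier dimension $1$ while its cube has Rouquier dimension $4$, see Example~\ref{ex:values}.

\begin{disclaimer}
Characteristic zero is used in both bounds, and we make no claim in positive characteristic. The generators are obtained by a compactness argument and are not explicit.
\end{disclaimer}

\begin{notation}
Throughout, $k$ is a field of characteristic zero.
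\begin{itemize}
\item $\perf X$ is the category of perfect complexes on $X$.
\item Pullbacks, pushforwards and tensor products of complexes are derived.
\item Complexes are indexed cohomologically, and $\Hom^\ast(A,B):=\bigoplus_n\Hom(A,B[n])$.
\end{itemize}
\end{notation}

\section{Generation}

We collect the facts on generation that will be needed, following \cite{BVdB,Rouquier,LO}. Fix an object $G$ of a triangulated category $\mathcal{T}$.

\begin{definition}
\hfill
\begin{enumerate}
\item $\langle G\rangle_0$ consists of the zero objects, and $\langle G\rangle_1$ of the retracts of finite sums of shifts of $G$. For $n\geq2$, the objects of $\langle G\rangle_n$ are the retracts of cones of maps from $\langle G\rangle_{n-1}$ to $\langle G\rangle_1$.
\item A map is \textbf{$G$-ghost} if $\Hom^\ast(G,-)$ sends it to zero. An \textbf{$n$-fold $G$-ghost map} is a composite of $n$ of these.
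\end{enumerate}
\end{definition}

\begin{remark}\label{rmk:ghost}
The ghost lemma says that every $n$-fold $G$-ghost map out of an object of $\langle G\rangle_n$ is zero \cite[Lemma 4.11]{Rouquier}. In the other direction, suppose $\mathcal{T}$ is $k$-linear and $\Hom^\ast(G,A)$ is finite dimensional for all $A$. The map from $A$ to the cone of $\Hom^\ast(G,A)\otimes_kG\to A$ is $G$-ghost. Iterating gives an $n$-fold $G$-ghost map $A\to A_n$ with fiber in $\langle G\rangle_n$. If an exact functor $\Psi$ kills this map, then $\Psi(A)\in\langle\Psi(G)\rangle_n$.
\end{remark}

\begin{theorem}[{\cite[Theorem 1.1]{LO}}]\label{thm:LO}
Let $X$ be a Noetherian scheme and $G\in\Db(X)$. If $\perf X\subseteq\langle G\rangle_n$, then $\Db(X)=\langle G\rangle_n$.
\end{theorem}

\section{Traces}

This section proves Theorem~\ref{thm:divisor}. We work with small $\Q$-linear stable $\infty$-categories, or equivalently pretriangulated dg categories, and write $\hom$ for mapping complexes. We use nonconnective $K$-theory. Hochschild homology $\HH$ and negative cyclic homology $\HN$ are taken over $\Q$.

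\begin{definition}\label{def:nil}
Let $F$ be an autoequivalence of $\cC$.
\begin{enumerate}
\item $\HH(\cC,F)$ is the Hochschild complex with coefficients in the bimodule $\hom(P,FQ)$. An exact functor $W\colon\cC\to\cC'$ with a natural transformation $WF\to F'W$ induces $\HH(\cC,F)\to\HH(\cC',F')$. In particular, $f\colon WF\to W[r]$ induces
\begin{displaymath}
\tr_f\colon\HH_r(\cC,F)\to\HH_0(\cC').
\end{displaymath}
\item In the category of pairs $(P,\ P\to FP)$, let $\Nil(\cC,F)$ be the thick subcategory generated by the objects $\iota P:=(P,0)$.
\end{enumerate}
For a line bundle $L$ on a scheme $T$, we abbreviate $(\perf T,-\otimes L)$ to $(T,L)$.
\end{definition}

The objects $\iota P$ satisfy
\begin{equation}\label{eq:squarezero}
\hom(\iota P,\iota Q)=\hom(P,Q)\oplus\hom(P,FQ)[-1],
\end{equation}
and $\Nil(\cC,F)$ is Morita equivalent to this trivial square-zero extension of $\cC$; see e.g.\ \cite[\S2]{RSW}. Its cyclic bar complex is graded by the number of entries from the second summand. As usual for a square-zero extension \cite{Goodwillie}, the part of weight one is the free mixed complex on $\HH(\cC,F)[-1]$. The negative cyclic homology of this part is $\HH(\cC,F)$. Composing the Chern character with the projection gives
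\begin{displaymath}
\nu\colon K(\Nil(\cC,F))\to\HN(\Nil(\cC,F))\to\HH(\cC,F).
\end{displaymath}
Both arrows are natural for exact functors commuting with the autoequivalences, and the second has a natural section. Moreover $\nu\circ K(\iota)=0$, because $\iota$ lands in weight zero.

\begin{lemma}\label{lem:devissage}
Suppose $\cC$ has a bounded $t$-structure for which $F$ is $t$-exact. Then $K_j(\iota)$ is an isomorphism for $j\geq0$. Hence $\nu$ vanishes on $K_j$ for $j\geq 0$.
\end{lemma}

\begin{proof}
The category of pairs inherits a bounded $t$-structure. The subcategory $\Nil(\cC,F)$ consists of the pairs whose cohomology objects have nilpotent structure map. So it has a bounded $t$-structure too, and by the theorem of the heart \cite{Barwick} we may replace both categories by their hearts. A nilpotent pair in the heart is filtered by the kernels of the iterates of its structure map, and the subquotients lie in the image of $\iota$. Quillen's d\'evissage theorem \cite{Quillen} gives the claim.
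\end{proof}

\begin{lemma}\label{lem:surjective}
Let $T$ be a quasi-projective $\Q$-scheme with a line bundle $L$. For $r>\dim T$, the map $\nu\colon K_r(\Nil(T,L))\to\HH_r(T,L)$ is surjective.
\end{lemma}

\begin{proof}
Consider presheaves of spectra on separated $T$-schemes $U$ of finite type. For such a presheaf $E$, write $E_{\mathrm{cdh}}$ for its cdh sheafification and $E^\circ$ for the fiber of $E\to E_{\mathrm{cdh}}$.

Let $V$ be the total space of $L|_U$. Then $\Nil(U,L)$ is the category of perfect complexes on $V$ supported on the zero section. A localizing invariant of it is thus the fiber of the restriction from $V$ to $V\setminus U$. The fiber of $K\to\HN$ satisfies cdh descent on $\Q$-schemes of finite type \cite[Theorem 4.6]{CHSW}; see also \cite[Appendix A]{LT}. It follows that
\begin{displaymath}
K(\Nil(-,L))^\circ\to\HN(\Nil(-,L))^\circ
\end{displaymath}
is an equivalence. The target has $\HH(-,L)^\circ$ as a direct summand. So the image of $\nu$ contains the kernel of $\HH_r(T,L)\to\pi_r\HH(-,L)_{\mathrm{cdh}}(T)$.

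It remains to show that $h_j(U):=\pi_j\HH(-,L)_{\mathrm{cdh}}(U)$ vanishes for $j>\dim U$. On smooth schemes, Hochschild homology agrees with its cdh sheafification \cite[\S2]{CHW}. By Zariski descent, this persists with coefficients in $L$. The homology sheaves are then $\Omega^q_{U/\Q}\otimes L$ with $q\leq\dim U$, which settles the smooth case. In general we may assume $U$ is reduced. Take a resolution $\widetilde U\to U$ that is an isomorphism away from a nowhere dense closed subset $U'$, with nowhere dense preimage $\widetilde U'$. We conclude by induction on dimension from the exact sequence $h_{j+1}(\widetilde U')\to h_j(U)\to h_j(\widetilde U)\oplus h_j(U')$.
\end{proof}

Let $\cA$ be the category of finitely presented contravariant additive functors on the homotopy category of $\cC$. By Freyd \cite{Freyd}, it is abelian, and homological functors from $\cC$ to an abelian category are the same as exact functors from $\cA$. Let $\tau^{\leq0}\cC$ be obtained from $\cC$ by truncating all mapping complexes, and let $\cS$ be its category of perfect modules. The functors $\tau^{\leq0}\cC\to\cC$ and $\tau^{\leq0}\cC\to\cA$ extend, for idempotent complete $\cC$, to exact functors
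\begin{displaymath}
\cC\xleftarrow{\ q\ }\cS\xrightarrow{\ h\ }D^b(\cA).
\end{displaymath}
The autoequivalence $F$ acts compatibly on all three categories. The localization sequence in the next proof was used for negative $K$-theory by Neeman \cite{Neeman} and by Ramzi, Sosnilo and Winges \cite{RSW}.

\begin{lemma}\label{lem:lift}
Suppose $\cC$ is idempotent complete and $r\geq1$. For each $\xi\in K_r(\Nil(\cC,F))$, there is $\xi'\in K_r(\Nil(\cS,F))$ with $\nu(\xi)=q_\ast\nu(\xi')$.
\end{lemma}

\begin{proof}
Write $y(P):=\tau^{\leq0}\hom(-,P)\in\cS$. For a fiber sequence $P'\to P\to P''$, the total cofiber of $y(P')\to y(P)\to y(P'')$ is the cokernel of $\Hom(-,P)\to\Hom(-,P'')$. Hence every object of $\cA$ lies in $\cS$ and is killed by $q$. Let $\cS_0\subseteq\cS$ consist of the modules with bounded cohomology belonging to $\cA$. It has a bounded $t$-structure for which $F$ is $t$-exact.

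For $Q\in\cC$, put $Q_n:=y(Q[n])[-n]=\tau^{\leq n}\hom(-,Q)$. The cones of the maps $y(Q)\to Q_n$ lie in $\cS_0$. Moreover,
\begin{displaymath}
\operatorname{colim}_n\hom(M,Q_n)=\hom(qM,Q)\qquad\text{for all }M\in\cS,
\end{displaymath}
as one sees on representable modules. In particular, the colimit vanishes for $M\in\cS_0$, so it computes maps from $M$ to $y(Q)$ in $\cS/\cS_0$. Thus $\cS_0\to\cS\to\cC$ is a localization sequence. By \eqref{eq:squarezero}, the same reasoning applies to the maps $\iota y(Q)\to\iota Q_n$. It shows that
\begin{displaymath}
\Nil(\cS_0,F)\to\Nil(\cS,F)\to\Nil(\cC,F)
\end{displaymath}
is a localization sequence up to retracts. Now compare the long exact sequences in $K$-theory. The maps $K_j(\iota)$ are naturally split injective, and $K_{r-1}(\iota)$ is an isomorphism for $\cS_0$ by Lemma~\ref{lem:devissage}. Therefore $\xi$ lifts modulo the image of $K_r(\iota)$, on which $\nu$ vanishes.
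\end{proof}

Let $\cV:=\operatorname{colim}_m\prod_{n\geq m}\perf\Q$ be the category of germs of sequences of perfect complexes. There is a natural map $\HH_0(\cV)\to\prod_n\Q/\bigoplus_n\Q$. For functors with values in $\cV$, we always compose $\tr_f$ with this map.

\begin{proposition}\label{prop:vanishing}
Suppose $\cC$ is idempotent complete and $r\geq1$. Let $W_0,\dots,W_r\colon\cC\to\cV$ be exact functors with natural transformations
\begin{displaymath}
\varphi_i\colon W_{i-1}\to W_i[1]\quad(1\leq i\leq r),\qquad\psi\colon W_rF\to W_0.
\end{displaymath}
Let $f\colon W_0F\to W_0[r]$ be their composite. If each $\varphi_i$ is zero on every object of $\cC$, then $\tr_f\circ\,\nu$ vanishes on $K_r(\Nil(\cC,F))$.
\end{proposition}

\begin{proof}
Define $\cV^\fil$ and $\mathcal{G}$ in the same way as $\cV$, starting respectively from finitely filtered perfect complexes and from finite dimensional graded vector spaces. The category $\mathcal{G}$ is abelian, and totalization gives $D^b(\mathcal{G})\to\cV$. The filtration by canonical truncations is a functor $\tau^{\leq0}\cV\to\cV^\fil$. Its associated graded is the cohomology functor $H^\ast\colon\tau^{\leq0}\cV\to\mathcal{G}$, followed by $\mathcal{G}\to\cV$. So each exact functor $W\colon\cC\to\cV$ determines, naturally in $W$, an exact functor $W^\fil\colon\cS\to\cV^\fil$ lifting $Wq$.

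Let $C_i$ be the fiber of $\varphi_i$. By hypothesis, the fiber sequence $W_i\to C_i\to W_{i-1}$ splits on each object. Therefore
\begin{displaymath}
W_i^\fil\to C_i^\fil\to W_{i-1}^\fil
\end{displaymath}
is again a fiber sequence, as this can be checked on the generators $y(P)$. Its boundary map lifts $\varphi_iq$. Composing these boundary maps with $\psi^\fil$ gives a lift $f^\fil\colon W_0^\fil F\to W_0^\fil[r]$ of $fq$.

For the same reason, $0\to H^\ast W_i\to H^\ast C_i\to H^\ast W_{i-1}\to0$ is an exact sequence of homological functors $\cC\to\mathcal{G}$. It extends to a sequence of exact functors $\cA\to\mathcal{G}$. The extension is still exact, since objects of $\cA$ have resolutions by representable functors. We obtain exact functors $\overline W_i\colon D^b(\cA)\to\cV$ and boundary maps $\overline W_{i-1}\to\overline W_i[1]$. Together with the extension of $H^\ast\psi$, they compose to $\overline f\colon\overline W_0F\to\overline W_0[r]$. By construction, $(\overline W_0h,\overline fh)$ is the associated graded of $(W_0^\fil,f^\fil)$.

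By additivity, forgetting a finite filtration and taking its associated graded induce the same map on Hochschild homology. Applying this in each coordinate of $\cV^\fil$ gives $\tr_f\circ\, q_\ast=\tr_{\overline f}\circ\, h_\ast$. With $\xi$ and $\xi'$ as in Lemma~\ref{lem:lift}, we find
\begin{displaymath}
\tr_f(\nu(\xi))=\tr_{\overline f}(h_\ast\nu(\xi'))=\tr_{\overline f}(\nu(h_\ast\xi')).
\end{displaymath}
This is zero by Lemma~\ref{lem:devissage} for $D^b(\cA)$.
\end{proof}

To apply this to a divisor, we need maps on the ambient scheme to be defined on a fixed thickening.

\begin{lemma}\label{lem:thickening}
Let $H$ be an effective Cartier divisor on a smooth variety $Z$, and factor its inclusion $i$ as $H\xrightarrow{j}T\xrightarrow{t}Z$ with $T=2H$. For $A,B\in\Db(H)$, every map $i_\ast B\to i_\ast A$ is the image under $t_\ast$ of a map $j_\ast B\to j_\ast A$.
\end{lemma}

\begin{proof}
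We must show that the adjoint map $t^\ast i_\ast B\to j_\ast A$ factors through the counit $t^\ast t_\ast j_\ast B\to j_\ast B$. It factors through the unit $t^\ast i_\ast B\to j_\ast i^\ast i_\ast B$, so it suffices to treat the latter. This unit is induced by the map of Fourier--Mukai kernels
\begin{displaymath}
\OO_H\otimes_{\OO_Z}\OO_T\to\OO_H\otimes_{\OO_Z}\OO_H
\end{displaymath}
on $H\times T$, these being the structure sheaves of the derived fiber products. Both have cohomology only in degrees $-1$ and $0$. In degree $-1$ the map is the natural one $\OO_H(-2H)\to\OO_H(-H)$, which is zero. So the map of kernels factors through the projection of its source onto $\cH^0$. That projection induces the counit.
\end{proof}

\begin{proposition}\label{prop:overQ}
Let $Z$ be smooth and projective over $\Q$ of pure dimension $N$, and let $i\colon H\to Z$ be an effective Cartier divisor. There is $G\in\perf H$ such that $i_\ast$ kills every $N$-fold $G$-ghost map in $\Db(H)$.
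\end{proposition}

\begin{proof}
We may assume $H$ is nonempty, so $N\geq1$. Put $L:=\omega_Z^{-1}$. A map $g\colon B\otimes L\to B[N]$ in $\perf Z$ has a Serre trace in $\Q$, which is a linear function of its class $[g]\in\HH_{-N}(Z,L^{-1})$. It also defines a transformation of the functor $\mathbb{R}\Gamma(Z,-\otimes B)$ as in Definition~\ref{def:nil}. The resulting map $\tr_g$ is $\langle-,[g]\rangle$ for the pairing
\begin{displaymath}
\HH_N(Z,L)\otimes\HH_{-N}(Z,L^{-1})\to\Q
\end{displaymath}
induced by $\mathbb{R}\Gamma(Z,-\otimes-)$. This pairing is perfect because $\perf Z$ is smooth and proper \cite{Shklyarov,Polishchuk}. Hence there is a single class $\eta\in\HH_N(Z,L)$ such that $\tr_g(\eta)$ is the Serre trace of $g$ for all $B$ and $g$.

Keep the notation of Lemma~\ref{lem:thickening}. The category $\perf T$ has countably many objects $P_1,P_2,\dots$ up to isomorphism. Set $G_n:=\bigoplus_{m\leq n}j^\ast P_m^\vee$, and suppose that no $G_n$ has the required property. For each $n$, choose $G_n$-ghost maps
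\begin{displaymath}
A^n_0\to A^n_1[1]\to\cdots\to A^n_N[N]
\end{displaymath}
whose composite is not killed by $i_\ast$. By Serre duality there is $\psi^n\colon i_\ast A^n_N\otimes L\to i_\ast A^n_0$ such that the composite $i_\ast A^n_0\otimes L\to i_\ast A_0^n[N]$ has Serre trace $1$. By Lemma~\ref{lem:thickening}, $\psi^n$ comes from a map on $T$.

Define $W_m\colon\perf T\to\cV$ by $W_m(P):=(\mathbb{R}\Gamma(T,P\otimes j_\ast A^n_m))_n$. The maps just chosen give transformations $\varphi_m$, $\psi$ and $f$ as in Proposition~\ref{prop:vanishing}. For fixed $P$, the $n$-th coordinate of $\varphi_m(P)$ vanishes for all large $n$, so that proposition applies. As $N>\dim T$, Lemma~\ref{lem:surjective} shows that $\tr_f$ vanishes on all of $\HH_N(T,L)$. However, the projection formula gives $\tr_f(t^\ast\eta)=(1,1,\dots)$, a contradiction.
\end{proof}

The passage to other fields trades each parameter of definition for one additional ghost map. This use of parameters goes back to the lower bounds of Rouquier \cite{Rouquier} and Oppermann \cite{Oppermann}.

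\begin{lemma}\label{lem:overk}
Let $Z$ be smooth and projective over $k$ of pure dimension $N$, and let $i\colon H\to Z$ be an effective Cartier divisor. There is $G\in\perf H$ with $i_\ast(\perf H)\subseteq\langle i_\ast G\rangle_N$.
\end{lemma}

\begin{proof}
Choose a smooth affine $\Q$-variety $B$ with $\Q[B]\subseteq k$, over which $Z$ has a smooth projective model $Z_B$ and $H$ extends to a relative Cartier divisor. Put $b:=\dim B$. Let $\overline Z$ be a smooth projective compactification of $Z_B$ over $\Q$, and let $\overline H$ be the closure of the divisor. Take $G\in\perf\overline H$ as in Proposition~\ref{prop:overQ}, and denote its pullbacks by $G$ as well. By Remark~\ref{rmk:ghost}, it is enough to show that $i_\ast$ kills the composite $\varphi$ of any $G$-ghost maps $A_0\to\cdots\to A_N$ in $\perf H$.

Suppose not. Spread these maps out over an affine variety $B'$ with $\Q[B]\subseteq\Q[B']\subseteq k$. After shrinking $B'$, we may assume that:
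\begin{itemize}
\item $B'\to B$ is smooth,
\item $\RHom(G,A_m)$ and $\RHom(i_\ast A_0,i_\ast A_N)$ are sums of shifts of free $\Q[B']$-modules,
\item the maps $A_{m-1}\to A_m$ are $G$-ghost, and $i_\ast\varphi$ is part of a basis.
\end{itemize}
The last two conditions are stable under base change. Replacing $B'$ by a subvariety, we may assume it is \'etale over $B$. Let $\kappa$ be the residue field of a closed point of $B'$. There are $b$ classes in $\Ext^1_{B'}(\kappa,\kappa)$ with nonzero product. They yield a sequence
\begin{displaymath}
A_0\otimes\kappa\to\cdots\to A_N\otimes\kappa\to A_N\otimes\kappa[1]\to\cdots\to A_N\otimes\kappa[b].
\end{displaymath}
All $N+b$ maps are $G$-ghost, because $\RHom(G,A_m\otimes\kappa)=\RHom(G,A_m)\otimes\kappa$. The image of the composite under $i_\ast$ is a nonzero element of $\Hom^\ast(i_\ast A_0,i_\ast A_N)\otimes\Ext^\ast_{B'}(\kappa,\kappa)$.

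Now push forward along the separated \'etale map $u\colon Z_{B'}\to\overline Z$ and its restriction over $\overline H$. Our objects have proper support, so they remain coherent. The maps remain $G$-ghost by adjunction. Finally, $u_\ast$ is faithful, since the identity functor is a retract of $u^\ast u_\ast$ \cite[proof of Theorem 3.5]{Balmer}. This contradicts the choice of $G$, as $\dim\overline Z=N+b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisor}]
(1) Choose a resolution $\pi\colon\widetilde Z\to Z$ with $\widetilde Z$ open and dense in a smooth projective scheme. Apply Lemma~\ref{lem:overk} to the closure of the divisor $\pi^\ast H$. Perfect complexes on $\widetilde Z$ extend to the compactification. Hence there is $G\in\Db(\widetilde Z)$ with $\pi^\ast(P\otimes\OO_H)\in\langle G\rangle_N$ for all $P\in\perf Z$. Since $\pi_\ast\OO_{\widetilde Z}=\OO_Z$, the projection formula gives $P\otimes\OO_H\in\langle\pi_\ast G\rangle_N$.

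(2) Apply (1) to the divisor $i\colon Z\times\{0\}\to Z\times\mathbb{A}^1$. We get $G$ with $i_\ast P\in\langle G\rangle_{N+1}$ for all $P\in\perf Z$. As $P$ is a retract of $i^\ast i_\ast P$, Theorem~\ref{thm:LO} gives $\dim\Db(Z)\leq N$. The opposite inequality is \cite[Proposition 7.16]{Rouquier}.
\end{proof}

\section{Squares}

We now prove the upper bound in Theorem~\ref{thm:main}. The first step is to find global equations for $X$, which we do by linkage \cite{PS}. Recall that if $f$ and $g=Mf$ are regular sequences of the same length in a Noetherian local ring, written as columns, then
\begin{equation}\label{eq:link}
(g):(f)=(g,\det M)\qquad\text{and}\qquad(g):(g,\det M)=(f);
\end{equation}
see \cite[\S2.3]{BH}.

\begin{lemma}\label{lem:zeroscheme}
Let $X$ be as in Theorem~\ref{thm:main}. Then $X$ is the zero scheme of a regular section of a vector bundle on a smooth quasi-projective scheme of pure dimension.
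\end{lemma}

\begin{proof}
Consider the following data: a smooth quasi-projective variety $Q$, a closed local complete intersection $T\subseteq Q$ of pure codimension $c\geq1$, and a section of a vector bundle on $Q$ whose restriction to $T$ is regular with zero scheme $X$. Such data exist with $T=X$. If $T$ is smooth along $X$, we are done. Otherwise let $x\in X$ be a closed point at which $T$ is singular. By Noetherian induction, it suffices to find new data for which $X\cap\operatorname{Sing}T$ is smaller.

For $m\gg0$, general sections $g_1,\dots,g_c$ of $I_T(m)$ generate $I_T$ at $x$ and vanish in codimension $c$. The ideal $J:=(g):I_T$ is trivial at $x$. Choose a section $h$ of some $J(m')$ with $h(x)\neq0$. Let $Q'$ be the total space of $\OO(m-m')^{\oplus c}$, with tautological section $v$. Put $g':=g+hv$, and let $T'\subseteq Q'$ be defined by $(g'):J\OO_{Q'}$.

We compute $T'$ at a point of $T$, viewed in the zero section. Let $f$ be a regular sequence generating $I_T$ there, and write $g=Mf$. By \eqref{eq:link} we have $h=a\det M+\beta g$ for a function $a$ and a row $\beta$. The matrix $U:=1+v\beta$ is invertible at our point, and
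\begin{displaymath}
g'=Ug+a\det(M)v=UMf',\qquad\text{where } f':=f+a\operatorname{adj}(M)U^{-1}v.
\end{displaymath}
The sequences $f'$ and $g'$ are regular because they are so modulo $v$. Moreover $(g',\det UM)=(g,\det M)=J\OO_{Q'}$. By \eqref{eq:link}, $T'$ is defined by $f'$.

After shrinking $Q'$ around $T$, we find that $T'$ is a local complete intersection of codimension $c$, on which $v$ is a regular section with zero scheme $T$. Adding $v$ to the given section produces new data. The scheme $T'$ is smooth wherever $T$ is. It is also smooth at $x$, where its equations are $g+hv=0$ with $h$ a unit.
\end{proof}

Adding squares to an equation is familiar from Kn\"orrer's work on hypersurfaces \cite{Knorrer}. Here each square raises the relevant threshold by $\frac12$.

\begin{proposition}\label{prop:upper}
Let $X$ be as in Theorem~\ref{thm:main}. If $e>2\df(X)$ is an integer, then $\dim\Db(X)\leq d+e-1$.
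\end{proposition}

\begin{proof}
By Lemma~\ref{lem:zeroscheme}, $X$ is the zero scheme of a regular section $f$ of a vector bundle $E$ of rank $c$ on a smooth quasi-projective scheme $Y$. Passing to $Y\times\mathbb{A}^1$ if needed, we may assume $c\geq1$. Choose a line bundle $M$ and a finite dimensional space $\Sigma$ of sections generating $E\otimes M^{-2}$. Let $P$ be the total space of $M^{\oplus e}$, with tautological sections $z_1,\dots,z_e$. For general $\sigma_1,\dots,\sigma_e\in\Sigma$, define
\begin{displaymath}
Z:=\{f=z_1^2\sigma_1+\cdots+z_e^2\sigma_e\}\subseteq P.
\end{displaymath}
The zero scheme of $z_1,\dots,z_e$ on $Z$ is $X$.

We claim that $Z$ has rational singularities. The ideal $\mathfrak{a}:=I_X+(z_1^2,\dots,z_e^2)$ is a sum of ideals in separate variables, so by \cite{Mustata},
\begin{displaymath}
\lct(\mathfrak{a})=\lct(Y,X)+e/2>c.
\end{displaymath}
Let $\widetilde P\to P$ be a log resolution of $\mathfrak{a}$ that is an isomorphism away from $X$, and write $\mathfrak{a}\OO_{\widetilde P}=\OO(-D)$. The inequality says that the integral divisor $K_{\widetilde P/P}-cD$ is effective.

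Regard $f-\sum z_j^2\sigma_j$ as a section of $E(-D)$, and let $\widetilde Z$ be its zero scheme. Where all $z_j^2$ vanish as sections of $M^2(-D)$, the section $f$ of $E(-D)$ does not, so $\widetilde Z$ avoids this locus. Elsewhere the sections $z_j^2\sigma$ with $\sigma\in\Sigma$ generate $E(-D)$. By Bertini's theorem, $\widetilde Z$ is smooth of codimension $c$ and meets each component of $D$ properly. Since $e\geq1$, it follows that $Z$ is a reduced local complete intersection of pure dimension $d+e$, and that $\pi\colon\widetilde Z\to Z$ is a resolution. Adjunction gives $\omega_{\widetilde Z}=\pi^\ast\omega_Z(K_{\widetilde P/P}-cD)$. Thus there are maps
\begin{displaymath}
\omega_Z\to\pi_\ast\pi^\ast\omega_Z\to\pi_\ast\omega_{\widetilde Z}\to\omega_Z.
\end{displaymath}
Their composite is the identity on a dense open subset, hence everywhere. So $\OO_Z\to\pi_\ast\OO_{\widetilde Z}$ splits, which proves the claim by \cite{Kovacs}.

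Discard the components of $Z$ that miss $X$. The inclusion $i\colon X\to Z$ is a regular embedding, and $H:=\{z_1=0\}$ is a Cartier divisor. Take $G$ as in Theorem~\ref{thm:divisor}(1), and let $A\in\perf X$. Then $i_\ast A$ is perfect and $z_1$ acts on it by zero. Hence it is a retract of $i_\ast A\otimes\OO_H\in\langle G\rangle_{d+e}$.

The group $\{\pm1\}^e$ acts on $Z$ by changing the signs of the $z_j$, and it fixes $X$ pointwise. So $i^\ast i_\ast A$ decomposes according to the characters of this group. The trivial character occurs in no positive exterior power of the conormal bundle of $X$. Therefore the counit $i^\ast i_\ast A\to A$ identifies $A$ with the invariant summand. We conclude that $\perf X\subseteq\langle i^\ast G\rangle_{d+e}$. The complex $i^\ast G$ is bounded, and Theorem~\ref{thm:LO} finishes the proof.
\end{proof}

\section{Factorizations}

The lower bound is a local statement, and we prove it in the following situation.

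\begin{setup}\label{setup:local}
Let $(S,\m)$ be the local ring at a closed point of a smooth $k$-scheme of dimension $n$. Let $I\subseteq\m$ be generated by a regular sequence $f_1,\dots,f_c$ with $c\geq1$. Put $R:=S/I$ and $d:=n-c$. Fix an integer $e\geq0$ with
\begin{displaymath}
\lct(I)\leq c-e/2,
\end{displaymath}
and set $r:=d+e$. Let $\theta$ generate the socle of $H^d_\m(R)$.

Choose a projective, surjective and generically finite morphism $\pi\colon Y_1\to\Spec S$, factoring through a log resolution of $I$, such that $Y_1$ is regular and integral and $I\OO_{Y_1}=\OO(-2D)$ for a Cartier divisor $D$. To find one, adjoin square roots of the $f_i$ to the function field and principalize the ideal they generate. Put $L:=\OO(-D)$, with inclusion $s\colon L\to\OO$. Then $f_i=s^2u_i$ for sections $u_i$ generating $L^2$. Let $\cK:=\pi^\ast R$ be the Koszul complex of $f_1,\dots,f_c$ on $Y_1$.
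\end{setup}

The threshold enters only through the next lemma. Its proof compares $\cK$ with the exact complex from Skoda's theorem \cite[\S9.6]{Lazarsfeld}. A related comparison is used for the Brian\c{c}on--Skoda theorem in \cite{MMRS}.

\begin{lemma}\label{lem:skoda}
Let $\cK\to\mathcal{Q}$ be a map in the derived category of $Y_1$. Suppose that $\cH^{-b}(\mathcal{Q})$ is zero for $2b\geq e$, and is killed by $s$ for $2b=e-1$. Then $\pi^\ast\theta$ maps to zero in $H^d_\m(Y_1,\mathcal{Q})$.
\end{lemma}

\begin{proof}
Inside the Koszul complex over the function field, let $\mathcal{E}$ be the subcomplex with $\bigwedge^j\OO^c\otimes L^{e-2j}$ in degree $-j$. It is a twist of the Koszul complex of $u_1,\dots,u_c$, so it is exact. Put $\cK':=\cK\cap\mathcal{E}$ and $\cK'':=\cK+\mathcal{E}$. There is a distinguished triangle $\cK'\to\cK\to\cK''\to\cK'[1]$.

Locally we can change basis so that $f=(s^2,0,\dots,0)$. One then reads off that $\cH^{-b}(\cK')$ is zero for $2b\leq e-2$, and is $s\cH^{-b}(\cK)$ for $2b=e-1$. With $b:=\lfloor e/2\rfloor$, the cohomology of $\cK'$ lies in degrees $\leq-b$, that of $\mathcal{Q}$ lies in degrees $\geq-b$, and $\cK'\to\mathcal{Q}$ is zero on $\cH^{-b}$. So this map is zero. It now suffices to show that $\pi^\ast\theta$ dies in $H^d_\m(Y_1,\cK'')$.

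For $a\geq0$, the module $H^i_\m(Y_1,L^{-a})$ is Matlis dual to $H^{n-i}(Y_1,\omega_{Y_1}\otimes L^a)$. It vanishes for $i<n$ by relative Kawamata--Viehweg vanishing, since $L$ is nef and $\pi$ is generically finite. Each term of $\cK''$ is a sum of such line bundles $L^{-a}$, and the term in degree $-c$ is $L^{e-2c}$. Projection onto that term is therefore an injection
\begin{displaymath}
H^d_\m(Y_1,\cK'')\to H^n_\m(Y_1,L^{e-2c}).
\end{displaymath}
The image of $\pi^\ast\theta$ comes from a socle element of $H^n_\m(S)$. The map $H^n_\m(S)\to H^n_\m(Y_1,L^{e-2c})$ is dual to the trace $H^0(Y_1,\omega_{Y_1}\otimes L^{2c-e})\to\omega_S\cong S$. Factoring this trace through the log resolution shows that its image lies in the multiplier ideal $\mathcal{J}(I^{c-e/2})$. By assumption this ideal is proper, so the socle is killed.
\end{proof}

Let $\Y:=\Spec S[y_1,\dots,y_c]$, with the $\mathbb{G}_m$-action giving each $y_i$ weight $2$, and put $W:=\sum y_if_i$. Let $\Y_1:=Y_1\times\mathbb{A}^c$, and let $\X$ be its blowup along the ideal $(\m,y_1,\dots,y_c)$. Write $E$ for the exceptional divisor and $\rho\colon\X\to\Y$ for the projection. Fix an equivariant ample line bundle $\OO(1)$ on $\X$ with even weights.

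A \textbf{factorization} on any of these three schemes is an equivariant vector bundle with an endomorphism of weight $1$ and square $W$. For two factorizations, $\sHom(T,T')$ carries a differential of weight $1$. Morphisms are computed by its \v{C}ech complex for an invariant affine cover, graded by weight plus \v{C}ech degree. This defines a dg enhanced triangulated category $\operatorname{MF}(-)$. Factorizations can be tensored with bounded complexes of equivariant vector bundles by totalizing with the usual signs.

\begin{remark}\label{rmk:mf}
We use the following standard facts.
\begin{enumerate}
\item On the regular schemes $\Y$ and $\Y_1$, one may allow coherent sheaves in place of vector bundles, after killing totalizations of exact sequences. The pullback $\rho^\ast$ has a right adjoint $\rho_\ast\colon\operatorname{MF}(\X)\to\operatorname{MF}(\Y)$ satisfying the projection formula. See \cite{BFK,EP}.
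\item Koszul duality gives an $S$-linear dg equivalence $\operatorname{MF}(\Y)\simeq\Db(R)$. It takes the Koszul factorization $T_0$, which resolves $S[y]/(y)$, to $R$. See \cite{Isik} and \cite[\S7]{BS}. We identify the two categories.
\end{enumerate}
\end{remark}

Let $C_m$ be the complex $\OO\to\OO(mE)$ in degrees $0$ and $1$, with its projection $\epsilon\colon C_m\to\OO$. The colimit of the $C_m$ is $\mathbb{R}\Gamma_E\OO_\X$. For $T\in\operatorname{MF}(\X)$, the object $\rho_\ast(T\otimes C_m)$ is killed by a power of $(\m,y)$. So it is finitely built from $S[y]/(\m,y)\cong T_0\otimes_SS/\m$. In other words, it is a perfect complex over $R$ with cohomology of finite length.

For $A\in\perf R$, a map $A\to\mathbb{R}\Gamma_\m A[d]$ has a trace in $H^d_\m(R)$. Given $g\colon T\to T\otimes C_m[d]$ and an integer $l$, we can thus define
\begin{displaymath}
\tau_l(g):=\tr\rho_\ast\big((g\circ\epsilon)\otimes\OO(l)\big)\in H^d_\m(R).
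\end{displaymath}
By cyclicity of traces, $\tau_l(g)$ does not change if $g$ is composed with $C_m\to C_{m'}$. Cyclicity also gives, for $a\colon T\to T'$ and $b\colon T'\to T\otimes C_m[d]$,
\begin{equation}\label{eq:cyclic}
\tau_l(b\circ a)=\tau_l((a\otimes C_m)\circ b).
\end{equation}

\begin{lemma}\label{lem:degree}
If $g\colon\rho^\ast T_0\to\rho^\ast T_0\otimes C_m[d]$ represents the pullback of $\theta\colon T_0\to\mathbb{R}\Gamma_{(\m,y)}T_0[d]$, then $\tau_l(g)=\deg(\rho)\,\theta\neq0$ for every $l$.
\end{lemma}

\begin{proof}
By cyclicity and the projection formula, $\tau_l(g)$ is the trace of $\theta\otimes1$ on $T_0\otimes\rho_\ast\OO(l)$. Represent $\rho_\ast\OO(l)$ by a finite complex of graded free $S[y]$-modules with even weights. Its Euler characteristic is $\deg\rho$. The claim follows from additivity of the trace along the stupid filtration.
\end{proof}

We next single out some factorizations with small Hom sheaves. On $\X$ and $\Y_1$ we have $W=s^2\ell$, where $\ell:=\sum y_iu_i$ is a section of $L^2$. Let $\widehat\X$ and $\widehat\Y_1$ be the double covers $w^2=\ell$, where $w$ is a section of $L$ of weight $1$. An equivariant vector bundle $V$ on either double cover gives a factorization
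\begin{displaymath}
\Phi(V):=(V,sw)
\end{displaymath}
on the base. The differential of $\cH:=\sHom(\Phi V,\Phi V')$ is $s\delta$, where $\delta$ is the graded commutator with $w$. Up to signs, $\cZ:=\ker\delta$ is the sheaf of homomorphisms $V\to V'$ on the double cover. The operator $\partial/\partial w$ on $\OO\oplus\OO w$ shows that $(\cH,\delta)$ is locally contractible. Hence $\cZ$ is a subbundle of $\cH$, and the cohomology of $(\cH,s\delta)$ is $\cZ\otimes\OO_D$. Define
\begin{displaymath}
\cN(V,V'):=\big[\cdots\xrightarrow{s\delta}\cH\xrightarrow{s\delta}\cH\xrightarrow{s\delta}\cZ\big],
\end{displaymath}
with $\cZ$ in degree $0$. We raise the weights of the term in degree $-i$ by $i$, so this is a complex of equivariant vector bundles. Summing the terms gives a map $\sigma\colon\cN(V,V')\to\cH$ compatible with the differentials.

By totalization, $\Phi$, $\cZ$, $\cN$ and $\sigma$ extend to bounded complexes $F,F'$ of equivariant vector bundles on the double cover. They are functorial for chain maps, and commute with pullback from $\Y_1$ to $\X$. For complexes on $\widehat\X$, let $\mathbb{H}_m(F,F')$ be the part of weight $-e$ in $H^r(\X,\cN(F,F')\otimes C_m)$. Since $r-e=d$, we obtain
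\begin{displaymath}
\sigma\colon\mathbb{H}_m(F,F')\to\Hom(\Phi F,\Phi F'\otimes C_m[d]).
\end{displaymath}
The point is that a map of degree $d$ may come from sheaf cohomology of the larger degree $r$.

\begin{lemma}\label{lem:class}
There are a bounded complex $F$ of equivariant vector bundles on $\widehat\X$, an integer $m$, and $g\in\mathbb{H}_m(F,F)$ with $\tau_l(\sigma g)\neq0$ for all $l$.
\end{lemma}

\begin{proof}
Locally on $Y_1$ some $u_i$ is a unit. So $\widehat\Y_1$ is locally an affine space over $Y_1$, with one coordinate of weight $1$ and $c-1$ coordinates of weight $2$. Let $F_0$ be a finite resolution of the structure sheaf of the zero section by equivariant vector bundles. Both $\Phi F_0$ and $\pi^\ast T_0$ resolve $\OO_{Y_1}$, so they are isomorphic. Viewed as a complex on $Y_1$, the sheaf $\sHom(\Phi F_0,\Phi F_0)$ is therefore quasi-isomorphic to $\pi^\ast R=\cK$.

Let $\cN_j$ and $\cZ_j$ be the parts of weight $j$ in $\cN(F_0,F_0)$ and $\cZ(F_0,F_0)$, again viewed on $Y_1$. For single bundles, the part of weight $j$ in $\cN(V,V')$, shifted by $[-j]$, is exactly the truncation $\tau^{\leq j}(\cH,s\delta)$. Hence $\sigma$ identifies the complexes $\cN_j[-j]$ with an exhaustive increasing filtration of $\sHom(\Phi F_0,\Phi F_0)$. Its graded pieces are quasi-isomorphic to $(\cZ_j\otimes\OO_D)[-j]$.

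The complex $\cZ(F_0,F_0)$ computes the self-extensions of the zero section of $\widehat\Y_1$. Locally these form an exterior algebra over $\OO_{Y_1}$ on classes of degree $1$, one of weight $-1$ and $c-1$ of weight $-2$. So $\cZ_{-j}$ is acyclic for $j<0$, and is quasi-isomorphic to a vector bundle in degree $\lceil j/2\rceil$ for $j\geq0$. Consequently, the cone $\mathcal{Q}$ of $\cN_{-e}[e]\to\cK$ is an iterated extension of $\OO_D$-modules, one in degree $-\lfloor j/2\rfloor$ for each $0\leq j<e$. It satisfies the hypotheses of Lemma~\ref{lem:skoda}. Thus $\pi^\ast\theta$ lifts to $H^r_\m(Y_1,\cN_{-e})$.

As $\cN(F_0,F_0)$ is acyclic away from $y=0$, this group is the part of weight $-e$ in $H^r_{(\m,y)}(\Y_1,\cN(F_0,F_0))$. Let $F$ be the pullback of $F_0$ to $\widehat\X$. The pullback of our lift is a class with support in $E$, so it is represented by some $g\in\mathbb{H}_m(F,F)$. Lemma~\ref{lem:degree} applies to $\sigma g$.
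\end{proof}

\begin{lemma}\label{lem:bundle}
If $r\geq2$, then in Lemma~\ref{lem:class} we can take $F$ to be a vector bundle.
\end{lemma}

\begin{proof}
Suppose $F$ lies in degrees $[p,q]$ with $p<q$. Choose a surjection $P\to F^q$, where $P$ is a finite sum of weight shifts of $\OO_{\widehat\X}(-t)$. The complex $\cN(\OO_{\widehat\X},F)\otimes C_m$ has coherent terms in degrees $\leq q+1$, and $\X$ has finite cohomological dimension. Since $r+q>q+1$, Serre vanishing gives $\mathbb{H}_m(P[-q],F)=0$ for $t\gg0$.

Let $a\colon F\to F'$ be the map to the cone of $P[-q]\to F$. By the vanishing, $g=b\circ a$ for some $b\in\mathbb{H}_m(F',F)$. By \eqref{eq:cyclic}, the class $a\circ b\in\mathbb{H}_m(F',F')$ has the same traces as $g$. The last differential of $F'$ is surjective. So $\tau^{\leq q-1}F'$ is a complex of vector bundles in degrees $[p,q-1]$, and its inclusion into $F'$ is locally a homotopy equivalence. We may thus replace $F$ by this shorter complex. After finitely many steps $F$ is a shifted vector bundle, and removing the shift changes the traces at most by a sign.
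\end{proof}

The last of the ghost maps below is a variant of the Koszul ghost maps in \cite{BIKO}.

\begin{proposition}\label{prop:lower}
In Setup~\ref{setup:local}, one has $\dim\Db(R)\geq d+e$.
\end{proposition}

\begin{proof}
There is nothing to prove for $r=0$. Suppose $r=1$. If $d=1$, the modules $R/t^a$ for a parameter $t$ cannot all lie in one $\langle G\rangle_1$. If $d=0$, then $\lct(I)<c$, so the Artinian ring $R$ is not a field. The complexes $R\to\cdots\to R$ whose differentials are a socle generator are indecomposable of arbitrary length. They cannot all lie in one $\langle G\rangle_1$, by Krull--Schmidt.

Now let $r\geq2$ and $G\in\Db(R)$. By the ghost lemma, it suffices to find a nonzero $r$-fold $G$-ghost map. Take a vector bundle $V$ and $g\in\mathbb{H}_m(V,V)$ as in Lemma~\ref{lem:bundle}, and put $T:=\Phi V$. The class $g$ comes from a bounded stupid truncation $\cN$ of $\cN(V,V)$. Suppressing the shift of weights, it is a map $\OO\to\mathcal{M}[r-1]$, where $\mathcal{M}:=\cN\otimes C_m[1]$ is a complex in degrees $\leq0$.

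Starting from $U_0:=\OO$, choose exact sequences of equivariant vector bundles $0\to U_j\to P_j\to U_{j-1}\to0$, with $P_j$ so negative that $\Hom(P_j,\mathcal{M}[i])=0$ for $i>0$. Then $g$ factors as
\begin{displaymath}
U_0\to U_1[1]\to\cdots\to U_{r-1}[r-1]\xrightarrow{h}\mathcal{M}[r-1].
\end{displaymath}
Put $T^{(j)}:=T\otimes U_j[j]$. Tensoring with $T$ and evaluating, we see that $\sigma g$ factors as $T=T^{(0)}\to\cdots\to T^{(r-1)}\xrightarrow{\overline h}T\otimes C_m[d]$. For $m'\geq m$, consider the $r$ maps
\begin{equation}\label{eq:ghosts}
T^{(0)}\otimes C_{m'}\to\cdots\to T^{(r-1)}\otimes C_{m'}\xrightarrow{\gamma}T\otimes C_{m'}[d],
\end{equation}
where $\gamma$ is $\overline h\circ\epsilon$ followed by the map induced by $C_m\to C_{m'}$. After we apply $\rho_\ast(-\otimes\OO(l))$, their composite has trace $\tau_l(\sigma g)\neq0$. It remains to choose $m'$ and $l$ so that each map becomes $G$-ghost.

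Write $\cH_G(-)$ for the cohomology of $\sHom(\rho^\ast G,-)$, which is a coherent equivariant sheaf on $\X$. The first $r-1$ maps in \eqref{eq:ghosts} vanish on every invariant affine open subset, so $\cH_G$ kills them. On such an open subset, $h$ is given by a map from $U_{r-1}$ to $\mathcal{M}^0=\cN^0(mE)$. So $\overline h$ factors there through $T(mE)[d-1]\to T\otimes C_m[d]$. It follows that $\gamma$ locally factors through
\begin{displaymath}
T^{(r-1)}\otimes C_{m'}\xrightarrow{\epsilon}T^{(r-1)}\to T^{(r-1)}((m'-m)E).
\end{displaymath}
The image of $\cH_G(\epsilon)$ consists of sections of $\cH_G(T^{(r-1)})$ supported on $E$. This coherent sheaf does not depend on $m'$, so the second arrow kills all such sections once $m'\gg0$. For such $m'$, all maps in \eqref{eq:ghosts} are killed by $\cH_G$.

Finally, let $T'$ be any of the finitely many objects in \eqref{eq:ghosts}. Apply Serre vanishing to $\sHom(\rho^\ast G,T')$ and to the kernel and image of its differential. For $l\gg0$ this gives
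\begin{displaymath}
\Hom^\ast(G,\rho_\ast(T'(l)))=H^0(\X,\cH_G(T')(l)).
\end{displaymath}
Hence all $r$ maps become $G$-ghost.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $e:=\lfloor2\df(X)\rfloor$. Proposition~\ref{prop:upper}, applied to $e+1$, gives $\dim\Db(X)\leq d+e$. Embed $X$ in a smooth scheme $Y$ with codimension $c\geq1$, and choose a closed point $x$ at which the log canonical threshold attains its minimum. Then $R=\OO_{X,x}$ and $e$ are as in Setup~\ref{setup:local}. Since $\Db(X)\to\Db(R)$ is essentially surjective, Proposition~\ref{prop:lower} gives $\dim\Db(X)\geq\dim\Db(R)\geq d+e$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In (1), the map $J_a(X')\to J_a(X)$ is smooth and surjective of relative dimension $m(a+1)$, so the two defects agree. Part (2) was shown in the preceding proof. Log canonical thresholds add under products \cite{Mustata}, so $\df(X^m)=m\df(X)$, which gives the limit in (3). The last assertion holds because $\Db(X^m)$ is the idempotent completed $m$-th tensor power of the dg category $\Db(X)$ \cite[\S4.6]{Gaitsgory}.
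\end{proof}

\begin{example}\label{ex:values}
\hfill
\begin{enumerate}
\item Let $X$ be a nonempty effective divisor on a smooth quasi-projective variety $Y$. Its Rouquier dimension is $\dim X$ if $\lct(Y,X)>\frac12$, and is $\dim X+1$ otherwise.
\item For $R=k[t_1,\dots,t_c]/(t_1^{a_1},\dots,t_c^{a_c})$, one has $\dim\Db(R)=\lfloor2\sum_i(1-1/a_i)\rfloor$. This equals $2c-1$ when all $a_i\geq2c$, about twice the lower bound of \cite{BIKO}.
\item A node has defect $0$ and a cusp has defect $\frac16$. So a quasi-projective curve with only nodes and cusps has Rouquier dimension $1$, where \cite{LO} gives the upper bound $2$. If the curve has a cusp, then its $m$-th power has Rouquier dimension $\lfloor4m/3\rfloor$. In particular, Rouquier dimension is not subadditive for products of projective varieties.
\end{enumerate}
\end{example}

\end{document}
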